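\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,palatino,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{defn}[thm]{Definition}
\newtheorem{algo}[thm]{Algorithm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{{\overline{\mathbb{Q}}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Sol}{\mathsf{Soluble}}
\newcommand{\Inf}{\mathsf{Infinite}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\let\phi\varphi

\title{The Complexity of Hilbert's Tenth Problem\\ in Two Unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

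\section*{The problem.}

Hilbert's tenth problem in two unknowns asks for a procedure that reads a polynomial $f\in\Z[x,y]$ and says whether $f(x,y)=0$ can be solved in integers. Alp\"oge and Lawrence \cite{AL} wrote down such a procedure and derived its termination from standard conjectures, with no bound on the running time. Height bounds announced in December 2026 by Alp\"oge and a collaborator (see \cite{Asiryan}) and by OpenAI \cite{OpenAI} remove the need for those conjectures.

It remains to say how hard the problem is. The fifth problem on Smale's list \cite{Smale} asks whether exponential time is enough. Height bounds alone do not answer this, because the least solution of $x^2-5^{2n+1}y^2=-1$ already has exponentially many digits. Granting Alp\"oge's bound, we show that the problem is $\NP$-complete.

\tableofcontents

\section{Introduction.}

The \emph{size} $s$ of $f\in\Z[x,y]$ is the number of bits in the list of its coefficients, one for each monomial of degree at most $\deg f$. This is essentially Smale's convention, and the degree is part of the input. Let $R$ be either $\Z$ or $\N=\{0,1,2,\ldots\}$. We write $\Sol(R)$ for the set of $f$ with a zero in $R^2$, and $\Inf(R)$ for the set of $f$ with infinitely many zeros in $R^2$.

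Our first theorem is unconditional.

\begin{thm}\label{thm:hard}
Let $R$ be $\Z$ or $\N$.
\begin{itemize}
\item $\Inf(R)$ is $\NP$-complete.
\item $\Sol(R)$ is $\NP$-hard.
\end{itemize}
In both cases hardness holds under deterministic polynomial-time many-one reductions, already for polynomials of degree $4$.
\end{thm}

The other theorems use Alp\"oge's announced bound for rational points on plane curves of genus at least two over $\Q$. We state it as Hypothesis \ref{hyp} and do not reprove it.

\begin{thm}\label{thm:main}
Hypothesis \ref{hyp} implies that $\Sol(\Z)$ and $\Sol(\N)$ are $\NP$-complete.
\end{thm}

So every soluble equation in two unknowns has a proof of solubility that can be checked in polynomial time, even when all its solutions are too long to write down.

If $f$ is absolutely irreducible, let $\gamma$ be the genus of the smooth projective model of $f=0$, and let $m$ be the number of geometric points of that model at which $x$ or $y$ has a pole. We call $f$ \emph{hyperbolic} if it is absolutely irreducible and $2\gamma-2+m>0$. The arithmetic input to Theorem \ref{thm:main} is the following form of Siegel's theorem, in which $h$ is the absolute logarithmic height.

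\begin{thm}\label{thm:siegel}
Hypothesis \ref{hyp} implies that there is an absolute constant $c$ with the following property. Let $f\in\Z[x,y]$ be hyperbolic of degree at most $d$, with coefficients of absolute value at most $e^\eta$, and let $N$ be a positive integer. Then every zero $(a,b)\in\Z[1/N]^2$ of $f$ satisfies
\[ \max(h(a),h(b))\leq (2d)^c\,(1+\eta+\log N). \]
\end{thm}

The proofs have the following ingredients.
\begin{itemize}
\item An integral point on a hyperbolic curve of genus $0$ or $1$ lifts to a twist of a cover of genus at least $2$. This is the classical argument of Chevalley and Weil (see \cite{Serre}). The usual versions first make the points at infinity rational, which can cost a field of degree $d!$. We instead use covers of degree polynomial in $d$ that treat all these points alike, and descend them to $\Q$ by expanding at the integral point itself.
\item We need bases of Riemann--Roch spaces whose heights are polynomial in $d$. Effective bases go back to Coates \cite{Coates} and Schmidt \cite{Schmidt}. We give a short proof of what we need using Wronskians.
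\item On the remaining curves, large solutions come from a line or from a Pell conic with a congruence condition; compare Poulakis--Voskos \cite{PV}. We show that the parametrization has polynomial size. Lagarias's certificates for quadratic equations \cite{Lagarias} then apply.
\item For hardness, a truth assignment is stored in the residues of the exponent of a Pell unit. Encoding assignments by residues or by roots of unity is an idea of Stockmeyer--Meyer \cite{SM} and Plaisted \cite{Plaisted}. We read off the residues modulo values of cyclotomic polynomials, so that no large primes have to be found, and we express each clause by two lines, so that the degree stays $4$.
\end{itemize}

Here is the consequence for Smale's question.

\begin{cor}\label{cor:smale}
Hypothesis \ref{hyp} implies that solubility in integers of an equation in two unknowns of size $s$ can be decided in time $2^{s^{O(1)}}$ and space $s^{O(1)}$. It can then be decided in polynomial time if and only if $\mathsf{P}=\NP$.
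\end{cor}

\begin{proof}
For the first statement, try each possible certificate in turn. The second holds for every $\NP$-complete problem.
\end{proof}

The closest earlier results are in degree two. There Manders and Adleman \cite{MA} proved that $\Sol(\N)$ is $\NP$-hard, and Lagarias \cite{Lagarias} proved membership in $\NP$. The reduction of \cite{MA} uses nonnegativity to confine an unknown to an interval, so it applies neither to $\Sol(\Z)$ nor to $\Inf(R)$.

We know the two December announcements only through accounts such as \cite{Asiryan} and \cite{Mello}. They may well contain versions of Theorem \ref{thm:siegel} and of the time bound in Corollary \ref{cor:smale}. Finally, we prove nothing about \emph{rational} points on curves of genus one. That part of the problem posed in \cite{AL} still rests on the finiteness of Tate--Shafarevich groups.

\subsection{Outline of the paper.}

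Section \ref{sec:input} states the results that we quote. Section \ref{sec:algos} gives the verifier and the reduction, and Section \ref{sec:proofs} proves Theorems \ref{thm:hard} and \ref{thm:main}. The later sections supply the estimates used there. Sections \ref{sec:size} and \ref{sec:functions} develop a calculus of algebraic functions of polynomial size, Section \ref{sec:hyperbolic} proves Theorem \ref{thm:siegel}, and Section \ref{sec:rational} treats the curves that are not hyperbolic.

\section{The results taken as input.}\label{sec:input}

\begin{hyp}\label{hyp}
Let $F\in\Q[U,V]$ be absolutely irreducible of degree at most $d$, with each coefficient of height at most $\eta$. Suppose that $U$ is nonconstant on $F=0$ and that the smooth projective model has genus at least two. Then every zero $(u,v)\in\Q^2$ of $F$ satisfies
\[ \max(h(u),h(v))\leq (15d)^{2\cdot 10^9}(1+\eta)+(15d)^{4\cdot 10^{16}}. \]
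\end{hyp}

This is the bound announced by Alp\"oge and an anonymous collaborator, as recorded in \cite[Assumption 1]{Asiryan}. According to that paper, Sutherland reports that a Lean proof of it has passed all checks. The values of the exponents play no role here.

We also use three established theorems.

\begin{thm}[Siegel \cite{Siegel}]\label{thm:siegelfinite}
A hyperbolic $f\in\Z[x,y]$ has finitely many zeros in $\Z^2$.
\end{thm}

\begin{thm}[Lagarias \cite{Lagarias}]\label{thm:lagarias}
The set of $q\in\Z[u,v]$ of degree at most $2$ that have a zero in $\N^2$ is in $\NP$.
\end{thm}

\begin{thm}[Schaefer \cite{Schaefer}]\label{thm:schaefer}
The following problem is $\NP$-complete. Given a nonempty collection $\mathcal S$ of three-element subsets of $\{1,\ldots,n\}$, decide whether some $I\subseteq\{1,\ldots,n\}$ meets every $S\in\mathcal S$ in exactly one element.
\end{thm}

We call $\mathcal S$ \emph{satisfiable} if there is such an $I$. We may assume that every index occurs in some $S$.

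\section{The main algorithms.}\label{sec:algos}

\subsection{$T_{\mathrm{verify}}$.}

A certificate will be either a solution or a family of solutions.

\begin{defn}\label{def:family}
A \emph{linear family} for $f$ is a pair $A,B\in\Z[t]$, not both constant, with $f(A,B)=0$. Its \emph{members} are the pairs $(A(t),B(t))$ with $t\in\N$.

A \emph{Pell family} for $f$ consists of integers $\Delta,k,M,u_0,v_0$ and polynomials $A,B\in\Z[u,v]$ satisfying the following conditions.
\begin{itemize}
\item $\Delta$ is positive and not a square, $k\neq0$, and $0\leq u_0,v_0<M$.
\item $M$ divides $A(u_0,v_0)$ and $B(u_0,v_0)$.
\item Let $\widetilde A,\widetilde B\in\Q(\sqrt\Delta)[w,w^{-1}]$ be obtained from $A/M$ and $B/M$ by substituting
\[ u=\frac{w+k/w}{2},\qquad v=\frac{w-k/w}{2\sqrt\Delta}. \]
Then $\widetilde A$ and $\widetilde B$ are not both constant, and $f(\widetilde A,\widetilde B)=0$.
\end{itemize}
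Its \emph{members} are the pairs $(A(u,v)/M,B(u,v)/M)$, where $(u,v)\in\N^2$ satisfies $u^2-\Delta v^2=k$ and $(u,v)\equiv(u_0,v_0)\pmod M$.

Every family is a \emph{$\Z$-family}. A family is an \emph{$\N$-family} if each of $A,B$ (in the linear case) or of $\widetilde A,\widetilde B$ (in the Pell case) is zero or has positive leading coefficient. Here $\sqrt\Delta>0$.
\end{defn}

Members of a family are integer zeros of $f$. In a certificate, polynomials are written densely and integers in binary.

\begin{algo}[$T_{\mathrm{verify}}$]\label{algo:verify}
On input $f$, $R$ and a string $\kappa$,
\begin{enumerate}
\item If $\kappa$ is a zero of $f$ in $R^2$, output \textup{\textsc{soluble}}.
\item If $\kappa$ is a linear $R$-family for $f$, output \textup{\textsc{infinite}}.
\item If $\kappa$ is a Pell $R$-family for $f$, followed by a valid certificate (Theorem \ref{thm:lagarias}) that
\[ (u_0+Mu)^2-\Delta(v_0+Mv)^2-k \]
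has a zero in $\N^2$, output \textup{\textsc{infinite}}.

(Such a zero exists exactly when the family has a member.)
\item Otherwise reject.
\end{enumerate}
\end{algo}

This runs in polynomial time. Apart from Lagarias's verifier, it only does arithmetic with integers and with dense Laurent polynomials over $\Q(\sqrt\Delta)$.

\subsection{$T_{\mathrm{reduce}}$.}

We write $\Phi_m$ for the $m$-th cyclotomic polynomial.

\begin{algo}[$T_{\mathrm{reduce}}$]\label{algo:reduce}
On input $(n,\mathcal S)$ as in Theorem \ref{thm:schaefer},
\begin{enumerate}
\item Let $q_1,\ldots,q_n$ be the first $n$ odd primes. Put $a:=q_1\cdots q_n$, $\Delta:=a^2-1$ and $\eps:=a+\sqrt\Delta$. Write $\eps^j=u_j+v_j\sqrt\Delta$ for $j\in\Z$.

(The exponent $j$ will stand for the set of $i$ with $j\equiv1\pmod{q_i}$.)
\item For each $S\in\mathcal S$, do the following.
\begin{enumerate}
\item Put $m_S:=\prod_{i\in S}q_i$ and $M_S:=\eps^{-(\deg\Phi_{m_S})/2}\,\Phi_{m_S}(\eps)$.

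(By Lemma \ref{lem:moduli}, the $M_S$ are pairwise coprime integers.)
\item For $i\in S$, let $r(S,i)\in[0,m_S)$ be the integer with $2r(S,i)\equiv1\pmod{q_i}$ and $r(S,i)\equiv0\pmod{m_S/q_i}$.
\item Call these three integers $r,r',r''$. Form the product $\ell_{r,r'}\,\ell_{r'',r''}$, where
\[ \ell_{r,r'}(u,v):=u_{r+r'}\,u-\Delta v_{r+r'}\,v-u_{r-r'}. \]
Replace $u^2$ by $1+\Delta v^2$, and write the result as $uP_S(v)+Q_S(v)$ with $\deg P_S\leq1$ and $\deg Q_S\leq2$.

(The two factors are a chord and a tangent of the conic $u^2-\Delta v^2=1$.)
\end{enumerate}
\item Put $M:=\prod_S M_S$. By the Chinese remainder theorem, find $P,Q\in\Z[v]$ of degrees $1$ and $2$ that are congruent to $P_S,Q_S$ modulo $M_S$ for every $S$. Take the leading coefficient of $P$ in $[M+1,2M]$, and all other coefficients of $P$ and $Q$ in $[1,M]$.

(Thus $P$ has no integer root.)
\item Output
\[ F(x,y):=(My-Q(x))^2-(1+\Delta x^2)P(x)^2. \]
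\end{enumerate}
\end{algo}

This also runs in polynomial time, since $m_S\leq q_n^3$ and $a$ has $O(n\log n)$ digits. The coefficient of $x^4$ in $F$ is nonzero because $\Delta$ is not a square, so $\deg F=4$.

\section{Proofs of Theorems \ref{thm:hard} and \ref{thm:main}.}\label{sec:proofs}

\begin{lem}\label{lem:moduli}
The $M_S$ are odd, pairwise coprime integers greater than $1$. In $\Z[\sqrt\Delta]$ we have $\eps^{m_S}\equiv1\pmod{M_S}$, and $\eps$ has order exactly $m_S$ modulo every maximal ideal containing $M_S$.
\end{lem}

\begin{proof}
Write $m=m_S$. Since $\eps+\eps^{-1}=2a$,
\[ M_S=\prod_{\substack{0<j<m/2\\ \gcd(j,m)=1}}\bigl(2a-2\cos(2\pi j/m)\bigr), \]
which is an integer greater than $1$. It is a unit multiple of $\Phi_m(\eps)$, so it divides $\eps^m-1$.

Work modulo a maximal ideal containing $M_S$, of residue characteristic $p$. Suppose that $p\mid 2a$. Then $\eps^2=2a\eps-1=-1$, so $\eps^4=\eps^m=1$, and $\eps=1$ because $m$ is odd. But $\Phi_m(1)=1$, because $m$ is not a prime power. This is a contradiction, so $p\nmid 2a$.

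In particular $M_S$ is odd and $p\nmid m$, so the root $\eps$ of $\Phi_m$ has order exactly $m$. The $m_S$ are distinct, so no maximal ideal contains two of the $M_S$.
\end{proof}

\begin{prop}\label{prop:reduce}
If $\mathcal S$ is satisfiable, then $F$ has infinitely many zeros in $\N^2$. Otherwise $F$ has no zero in $\Z^2$.
\end{prop}

\begin{proof}
If $w=u+v\sqrt\Delta$ has norm $1$, then
\begin{equation}\label{eq:chord}
\begin{aligned}
2\ell_{r,r'}(u,v)&=w\eps^{-r-r'}+w^{-1}\eps^{r+r'}-\eps^{r-r'}-\eps^{r'-r}\\
&=w^{-1}\eps^{-r-r'}(w-\eps^{2r})(w-\eps^{2r'}).
\end{aligned}
\end{equation}

Suppose that $I$ meets each $S$ exactly once. Take any $j>0$ with $j\equiv1\pmod{q_i}$ for $i\in I$ and $j\equiv0\pmod{q_i}$ for $i\notin I$. If $S\cap I=\{i\}$, then $j\equiv2r(S,i)\pmod{m_S}$, so $\eps^j\equiv\eps^{2r(S,i)}\pmod{M_S}$. Since $M_S$ is odd, \eqref{eq:chord} shows that $M_S$ divides $u_jP_S(v_j)+Q_S(v_j)$. Hence
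\[ (x,y)=\left(v_j,\ \frac{u_jP(v_j)+Q(v_j)}{M}\right) \]
is a zero of $F$ in positive integers. Different $j$ give different zeros.

Conversely, let $(x,y)\in\Z^2$ be a zero of $F$. Put $v:=x$ and $u:=(My-Q(v))/P(v)$. Then $u$ is rational and $u^2=1+\Delta v^2$, so $u\in\Z$. The fundamental solution of this Pell equation is $(a,1)$, so $w:=u+v\sqrt\Delta=\pm\eps^j$ for some $j\in\Z$.

Fix $S$ and a maximal ideal containing $M_S$. As $M_S$ divides $uP(v)+Q(v)$, formula \eqref{eq:chord} gives $\pm\eps^j=\eps^{2r(S,i)}$ in the residue field, for some $i\in S$. Both the characteristic and the order of $\eps$ are odd, so the sign is $+$. Lemma \ref{lem:moduli} now gives $j\equiv2r(S,i)\pmod{m_S}$. Therefore $I:=\{i:j\equiv1\pmod{q_i}\}$ meets $S$ exactly once.
\end{proof}

\begin{lem}\label{lem:sound}
An $R$-family that has a member has infinitely many members in $R^2$.
\end{lem}

\begin{proof}
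For a linear family, let $t\to+\infty$. For a Pell family, let $(u,v)\in\N^2$ give a member, so that $w=u+v\sqrt\Delta\geq1$. Choose a unit $\theta>1$ of norm $1$ in $\Z[\sqrt\Delta]$ with $\theta\equiv1\pmod M$. The numbers $w\theta^j$ have norm $k$, lie in the same class modulo $M$, and tend to $+\infty$. So for large $j$ their coordinates are positive, and they give the members $(\widetilde A(w\theta^j),\widetilde B(w\theta^j))$. Infinitely many of these are distinct. For an $\N$-family they eventually lie in $\N^2$.
\end{proof}

Thus every output of $T_{\mathrm{verify}}$ is correct. That short certificates exist follows from the next proposition, which is proved unconditionally in Section \ref{sec:rational}.

\begin{prop}\label{prop:structure}
There is an absolute constant $c$ with the following property. Let $f\neq0$ have size $s$. Then every zero of $f$ in $R^2$ satisfies at least one of the following.
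\begin{enumerate}[(i)]
\item It has bit length at most $(2s)^c$.
\item It is a member of an $R$-family for $f$ of bit length at most $(2s)^c$.
\item It is a zero of a hyperbolic factor of $f$ in $\Z[x,y]$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:hard}.]
All the hardness statements follow from Theorem \ref{thm:schaefer} and Proposition \ref{prop:reduce}.

Let $f\in\Inf(R)$. If $f=0$, the linear family $(t,0)$ is a certificate. Otherwise only finitely many zeros satisfy (i), and by Theorem \ref{thm:siegelfinite} only finitely many satisfy (iii). So some zero satisfies (ii). By Theorem \ref{thm:lagarias} there is then a string of polynomial length on which $T_{\mathrm{verify}}$ outputs \textsc{infinite}. Together with Lemma \ref{lem:sound}, this shows that $\Inf(R)\in\NP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
It remains to show that $\Sol(R)\in\NP$. We accept when $T_{\mathrm{verify}}$ gives either output. Suppose that $f\neq0$ has a zero in $R^2$. In cases (i) and (ii) there is a certificate of polynomial length, as above. In case (iii) we may take the factor to be primitive, and then it has size polynomial in $s$ by (H2) below. By Theorem \ref{thm:siegel} with $N=1$, the zero itself has polynomial length.
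\end{proof}

\section{Some remarks on size.}\label{sec:size}

\subsection{Bounded and small quantities.}

From now on we fix parameters $d\geq1$ and $\Theta\geq1$. We write $A\preccurlyeq B$ if $A\leq(2d)^cB$ for a constant $c$. A quantity is \emph{bounded} if its absolute value is $\preccurlyeq1$. A point of $\PP^1(\Qbar)$ is \emph{small} if its height is $\preccurlyeq\Theta$; in particular $\infty$ is small. A polynomial over $\Qbar$ in one or two variables is \emph{small} if it has bounded degree and small coefficients.

In each statement below, the constants $c$ in the conclusion depend only on those in the hypotheses. The statements are nested only to an absolutely bounded depth, so the final constants are absolute.

We use three standard facts. The height $h(G)$ of a polynomial is the projective height of its vector of coefficients.
\begin{enumerate}
\item[(H1)] We have $h(1/\alpha)=h(\alpha)$. If $\Psi\in\Z[T_1,\ldots,T_r]$ is nonzero and $\|\Psi\|_1$ is the sum of the absolute values of its coefficients, then \cite[Lemma 3.7]{Waldschmidt}
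\[ h(\Psi(\alpha_1,\ldots,\alpha_r))\leq\log\|\Psi\|_1+\sum_i(\deg_{T_i}\Psi)\,h(\alpha_i). \]
\item[(H2)] If $G_1$ divides $G\neq0$ in $\Qbar[X,Y]$, then $h(G_1)\leq h(G)+2\deg G$ \cite[Theorem 1.6.13]{BG}. In particular the same bound holds for the roots of a polynomial in one variable.
\item[(H3)] Consider a homogeneous linear system of bounded size with small coefficients. Its solution space has a basis with small entries. If the solution space is defined over a field $L$, the basis can be taken over $L$.
\end{enumerate}
For (H3), use the reduced row echelon form of the system. Its entries are ratios of minors, and its nonzero rows depend only on the solution space.

We say that a property holds \emph{outside a small integer} if it holds at every finite place not dividing some small positive integer. A product of boundedly many small integers is small, so boundedly many such conditions can be combined.

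\subsection{Monic models.}

\begin{lem}\label{lem:monic}
Let $f\in\Z[X,Y]$ be small and irreducible over $\Q$, of degree $n\geq1$. There are small integers $\lambda$ and $c_0\neq0$ such that
\[ f^*(X,Y):=c_0^{n-1}f(X+\lambda Y/c_0,\ Y/c_0) \]
is a small polynomial in $\Z[X,Y]$ that is monic in $Y$. The singular points of $f=0$ have small coordinates. If $f=0$ has a nonsingular rational point, then $f$ is absolutely irreducible.
\end{lem}

\begin{proof}
Let $f_n$ be the top homogeneous part of $f$. Choose $\lambda\in\{0,\ldots,n\}$ with $c_0:=f_n(\lambda,1)\neq0$. This gives the first claim. At a singular point of $f^*=0$, the coordinate $X$ is a root of the discriminant of $f^*$ with respect to $Y$, which is nonzero and small. So $X$, and then $Y$, is small by (H2). Finally, the factors of $f$ over $\Qbar$ are Galois conjugate, so a rational zero lies on all of them. It is singular if there are two or more.
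\end{proof}

A zero $(a,b)$ of $f$ corresponds to the zero $(a-\lambda b,\,c_0b)$ of $f^*$.

By a \emph{small curve} we mean the smooth projective model $C/\Q$ of a small, absolutely irreducible $F\in\Z[X,Y]$ that is monic of positive degree in $Y$. We write $x,y$ for its coordinate functions. Every pole of $y$ is a pole of $x$, and we call the poles of $x$ the \emph{points at infinity}. If $F=f^*$, their number is the integer $m$ attached to $f$ in the introduction.

\section{Fundamental estimates for algebraic functions.}\label{sec:functions}

\subsection{Small functions.}

Let $K/\Qbar(x)$ be an extension of bounded degree, and let $Z$ be the smooth projective curve with function field $K$. We call $\phi\in K$ \emph{small} if $G(x,\phi)=0$ for some nonzero small polynomial $G$.

\begin{lem}\label{lem:test}
\begin{enumerate}[(a)]
\item A function $\phi\in K$ is small if and only if it has bounded degree as a map $Z\to\PP^1$ and
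\[ h(\phi(Q))\preccurlyeq\Theta+h(x(Q)) \]
for all but a bounded number of $Q\in Z(\Qbar)$.
\item Let $\phi,\psi\in K$ be small, with $\phi$ nonconstant. Then the irreducible polynomial relation between them is small, once one of its nonzero coefficients is normalized to be $1$. Moreover $h(\psi(Q))\preccurlyeq\Theta+h(\phi(Q))$ for every $Q\in Z(\Qbar)$.
\end{enumerate}
\end{lem}

\begin{proof}
We make two observations.

First, suppose that $\phi$ is nonconstant and that $G(\phi,\psi)=0$ with $G$ nonzero and small. By (H2) we may take $G$ irreducible. It defines a curve in $\PP^1\times\PP^1$ that is not a fibre of the first projection. So for every $Q$, specializing the first variable to $\phi(Q)$ gives a nonzero binary form vanishing at $\psi(Q)$. By (H1) and (H2), $h(\psi(Q))\preccurlyeq\Theta+h(\phi(Q))$.

Second, suppose that $\phi$ and $\psi$ both satisfy the condition in (a), with $\phi$ nonconstant. Their irreducible relation $G$ has bounded degree $e\leq\deg\phi+\deg\psi$. Consider the points $Q$ with $x(Q)\in\{1,\ldots,k\}$, and discard the exceptional points and the poles of $\phi$ and $\psi$. Since $\phi$ takes each value at most $\deg\phi$ times, a bounded $k$ yields more than $e^2$ distinct points $(\phi(Q),\psi(Q))$, all with small coordinates. By B\'ezout's theorem, the polynomials of degree at most $e$ vanishing at these points are the scalar multiples of $G$. By (H3), $G$ is small after normalization.

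A small function has bounded degree, and $x$ itself satisfies the condition in (a). Applying the two observations to the pair $(x,\phi)$ proves (a). Applying them to $(\phi,\psi)$ then proves (b).
\end{proof}

In particular a small function takes small values at all points where $x$ is small, including the poles of $x$.

\begin{lem}\label{lem:closure}
The following elements of $K$ are small: the inverse of a nonzero small function; a sum or product of boundedly many small functions; a determinant of bounded size with small entries; and $d^k\phi/dx^k$, for $\phi$ small and $k$ bounded.
\end{lem}

\begin{proof}
The first three claims follow from Lemma \ref{lem:test}(a) and (H1), applied away from the boundedly many poles involved.

For the last, let $G(X,T)$ be the irreducible relation between $x$ and $\phi$, of degree $e$, and put $\mathcal D:=G_T\partial_X-G_X\partial_T$. Then $d^k\phi/dx^k$ is the value at $(x,\phi)$ of $\Psi_k/G_T^{2k-1}$, where
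\[ \Psi_1=-G_X,\qquad \Psi_{k+1}=G_T\,\mathcal D\Psi_k-(2k-1)\Psi_k\,\mathcal DG_T. \]
Regard $\Psi_k$ as an integer polynomial in $X$, $T$ and the coefficients of $G$. By induction it has degree $O(ke)$, and $\|\Psi_k\|_1\leq(2ke)^{O(k)}$. So Lemma \ref{lem:test}(a) and (H1) apply again.
\end{proof}

\subsection{Smallness of Riemann--Roch spaces.}

For the rest of this section $C$ is a small curve, given by $F$ of degree $n$ in $Y$. For a divisor $E$, let $H^0(E)$ be the space of $\phi\in\Qbar(C)$ with $\operatorname{div}\phi\geq-E$, together with $0$.

\begin{lem}\label{lem:RR}
Let $E$ be a divisor supported at infinity, with bounded coefficients, defined over a number field $L$. Then $H^0(E)$ has a basis of functions $B(x,y)/F_Y(x,y)$, where the $B\in L[X,Y]$ are small polynomials. In particular these functions are small.
\end{lem}

\begin{proof}
Write $F(x,T)/(T-y)=\sum_{j<n}b_jT^j$, where the $b_j\in\Z[x,y]$ have bounded degree. For $\phi\in H^0(E)$, Lagrange interpolation gives
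\[ \phi\cdot F_Y(x,y)=\sum_{j<n}\Tr_{\Qbar(C)/\Qbar(x)}(\phi b_j)\,y^j. \]
Each $\phi b_j$ has poles only at infinity, of bounded order, so each trace is a polynomial in $x$ of bounded degree. Hence $H^0(E)$ lies in the span $V$ of the functions $x^iy^j/F_Y$ with $j<n$ and $i$ bounded. List these as $\omega_1,\ldots,\omega_r$. They are small, linearly independent and defined over $\Q$.

Let $\Sigma$ be the set of points where $x=\infty$ or $F_Y=0$. It has bounded cardinality, and $x$ is small on it, since the finite values are roots of the discriminant of $F$. Elements of $V$ are regular outside $\Sigma$. So $H^0(E)$ is the intersection over $Q\in\Sigma$ of the spaces
\[ V_Q:=\{\phi\in V:\ord_Q\phi\geq-E_Q\}, \]
where $E_Q$ is the coefficient of $Q$ in $E$. By (H3) it suffices to cut out each $V_Q$ by at most $r$ linear equations with small coefficients in the basis $(\omega_i)$.

Let $k$ be the codimension of $V_Q$; we may assume that $k\geq1$. The Wronskian with respect to $x$ is an alternating $k$-form $W$ on $V$ with values in $\Qbar(C)$. Its coordinates $W_I$ in the basis $(\omega_i)$, indexed by the $k$-element subsets $I$ of $\{1,\ldots,r\}$, are small by Lemma \ref{lem:closure}.

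Let $t$ be a uniformizer at $Q$. The Wronskian with respect to $t$ is $W$ times a fixed power of $dx/dt$. On functions of distinct orders $a_1,\ldots,a_k$ it has order exactly $\sum a_i-\binom k2$, since its leading coefficient is a nonzero multiple of the Vandermonde determinant of the $a_i$.

Now choose a basis of $V$ with strictly increasing orders at $Q$. The space $V_Q$ is spanned by all but the first $k$ elements. The Wronskian of the first $k$ has strictly smaller order than that of any other $k$ of them. So if $W_J$ has least order at $Q$ among the $W_I$, then $W/W_J$ specializes at $Q$ to a generator of $\bigwedge^k(V/V_Q)^\vee$.

In other words, the numbers $p_I:=(W_I/W_J)(Q)$ are Pl\"ucker coordinates of the annihilator of $V_Q$. They are small by Lemma \ref{lem:test}(b). Since $p_J=1$, that annihilator has a basis whose entries are $0$ or of the form $\pm p_I$.
\end{proof}

\subsection{Smallness of the set of bad primes.}

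\begin{lem}\label{lem:primes}
Let $L$ be a number field of bounded degree.
\begin{enumerate}[(a)]
\item If $\alpha\in L^\times$ is small, then outside a small integer $\alpha$ is a unit and $\Q(\alpha)/\Q$ is unramified.
\item If $\phi\in L(C)$ is small and has poles only at infinity, then $\rho\phi$ is integral over $\Z[x]$ for some small positive integer $\rho$.
\item Let $\phi,\psi\in L(C)$ be small, with $\phi$ nonconstant and with no common zero on $C$. Let $Q$ be a point where both are finite. Then, outside a small integer, $\phi(Q)$ and $\psi(Q)$ do not both have positive valuation.
\item If $L/\Q$ is unramified outside a small integer, then $L$ has a $\Q$-basis of small numbers.
\item If $C$ has genus at most $1$, then the field of definition of a point at infinity has degree at most $n$ and is unramified outside a small integer.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The minimal polynomial of $\alpha$ over $\Z$ is small. Take the product of its leading coefficient, its constant term and its discriminant. Note also that the leading coefficient is a small denominator for $\alpha$.

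(b) The function $\phi$ is integral over $\Qbar[x]$, so its irreducible relation with $x$ can be taken monic in $\phi$. The coefficients then lie in $L$, and they are small by Lemma \ref{lem:test}(b). Let $\rho$ be a small common denominator for them.

(c) The irreducible relation $G$ defines the image of $(\phi,\psi)\colon C\to\PP^1\times\PP^1$. So $G(0,0)\neq0$, and we normalize by $G(0,0)=1$. The coefficients are then small elements of $L$, hence integral outside a small integer. Now use $G(\phi(Q),\psi(Q))=0$.

(d) Let $\nu=[L:\Q]$. By the Dedekind--Hensel bound for the different, each prime divides $\operatorname{disc}L$ to a power at most $\nu(1+\log_2\nu)$. So $\operatorname{disc}L$ is small. Minkowski's second theorem gives linearly independent algebraic integers $\theta_1,\ldots,\theta_\nu\in L$ with $\prod_j\max_\sigma|\sigma\theta_j|\leq|\operatorname{disc}L|^{1/2}$. Every factor is at least $1$, so every $\theta_j$ is small.

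(e) The Galois group permutes the at most $n$ points at infinity. If $Q$ is one of them, Lemma \ref{lem:RR} gives a nonconstant function $B/F_Y\in H^0(2Q)$ defined over $\Q(Q)$. Its only pole is $Q$, so the coefficients of $B$ generate $\Q(Q)$. Apply (a) to the nonzero ones.
\end{proof}

\section{Integral points on hyperbolic curves.}\label{sec:hyperbolic}

\subsection{Descent of a cover to $\Q$.}

In the next lemma nothing is assumed about the height of $P$.

\begin{lem}\label{lem:descent}
Let $C$ be a small curve, and let $P\in C(\Q)$ have $x(P)\neq\infty$. Let $L$ be a number field of bounded degree, unramified outside a small integer, and let $\mu$ be a bounded positive integer. Let $g_1,\ldots,g_r\in L(C)$ be small, where $r\leq2$. Suppose that
\begin{itemize}
\item each $g_i(P)$ lies in $L^\times$, and outside a small integer its normalized valuations are divisible by $\mu$;
\item the field $K$ generated over $\Qbar(C)$ by the $\mu$-th roots of all $\Gal(\Qbar/\Q)$-conjugates of the $g_i$ has bounded degree over $\Qbar(C)$.
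\end{itemize}
Then there are a small curve $C'$ with $\Qbar(C')\cong K$ over $\Qbar(x)$, and a point $P'\in C'(\Q)$ with $x(P')=x(P)$.
\end{lem}

\begin{proof}
Let $L'$ be obtained from $L$ by adjoining one $\mu$-th root of each $g_i(P)$. It has bounded degree. By the first assumption it is unramified outside a small integer, which we take divisible by $\mu$. By Lemma \ref{lem:primes}(d) it has a small basis $(\theta_j)$.

Choose a uniformizer $z\in\Q(C)$ at $P$. This embeds $\Q(C)$ in $\Q((z))$ and $\Qbar(C)$ in $\Qbar((z))$, compatibly with the Galois action on coefficients. The binomial series gives $\phi_i\in L'[[z]]$ with $\phi_i^\mu=g_i$. As $\sigma$ runs over the embeddings of $L'$ in $\Qbar$, the series $\sigma\phi_i$ generate a copy of $K$ over $\Qbar(C)$. Each of them is small: if $G(x,g_i)=0$, then $(\sigma G)(x,(\sigma\phi_i)^\mu)=0$.

Put
\[ \psi_{ij}:=\sum_\sigma\sigma(\theta_j)\,\sigma(\phi_i)\ \in\ K\cap\Q((z)). \]
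These functions are small by Lemma \ref{lem:closure}. The matrix $(\sigma\theta_j)$ is invertible, so $y$ and the $\psi_{ij}$ generate $K$ over $\Qbar(x)$. Let $e:=[K:\Qbar(x)]$. A linear combination of these generators is a primitive element unless its coefficients are a zero of a certain nonzero polynomial of degree less than $e^2$. So some combination $\psi$ with integer coefficients in $[0,e^2]$ satisfies $K=\Qbar(x,\psi)$. It is small and lies in $\Q((z))$.

The irreducible relation between $x$ and $\psi$ is small by Lemma \ref{lem:test}(b). It is Galois invariant up to a scalar, because $x$ and $\psi$ lie in $\Q((z))$. So we may take it to be a small polynomial over $\Z$. Multiplying $\psi$ by the leading coefficient of this relation, a small element of $\Z[x]$, makes the relation monic. This defines $C'$.

The $z$-adic valuation on $\Q(C')=\Q(x,\psi)\subseteq\Q((z))$ has residue field $\Q$ and is positive on $x-x(P)$. It defines $P'$.
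\end{proof}

\subsection{Proof of Theorem \ref{thm:siegel}.}

\begin{prop}\label{prop:siegel}
Assume Hypothesis \ref{hyp}. Let $C$ be a small curve of genus $\gamma$ with $m$ points at infinity, where $2\gamma-2+m>0$. Let $N$ be a small positive integer. If $P\in C(\Q)$ and $x(P)\in\Z[1/N]$, then $x(P)$ is small.
\end{prop}

\begin{proof}
Let $Q_1,\ldots,Q_m$ be the points at infinity. The divisor $D:=Q_1+\cdots+Q_m$ is defined over $\Q$. Put $L_0:=\Q(Q_1)$; when $\gamma\leq1$ this field is controlled by Lemma \ref{lem:primes}(e). We will repeatedly use the following consequence of Lemma \ref{lem:primes}(b).
\begin{quote}
$(*)$ If a small function is defined over a field of bounded degree and has poles only at infinity, then its value at $P$ is integral outside a small integer.
\end{quote}
There are four cases, and each of the last three is reduced to earlier ones.

\medskip\noindent\emph{Case 1: $\gamma\geq2$.} The pair $(x(P),y(P))$ is a rational zero of $F$, and Hypothesis \ref{hyp} applies.

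\medskip\noindent\emph{Preparation in genus one.} Take $O:=Q_1$ as the origin. Lemma \ref{lem:RR} gives small functions $\xi,\zeta\in L_0(C)$ with poles of orders $2$ and $3$ at $O$ and no other poles. Their relation is a Weierstrass cubic, which is small by Lemma \ref{lem:test}(b). The usual linear substitutions over $L_0$ preserve smallness, so we may assume that
\[ \zeta^2=\xi^3+a_4\xi+a_6=(\xi-e_1)(\xi-e_2)(\xi-e_3), \]
with $a_4$, $a_6$ and the $e_i$ small. If $\xi(P)$ is small, then so is $x(P)$, by Lemma \ref{lem:test}(b).

\medskip\noindent\emph{Case 2: $\gamma=1$ and $m\geq2$.} Choose $T\in C(\Qbar)$ such that $[m]T$ is the sum of the $Q_i$ in the group law. That sum is defined over $L_0$, so $L:=L_0(T)$ has degree at most $m^2$ over $L_0$.

The canonical height $\hat h$ differs from $\frac12h\circ\xi$ by $O(1+h(a_4)+h(a_6))$, with an absolute implied constant \cite{Zimmer}. The $\xi(Q_i)$ are small by Lemma \ref{lem:test}(b). Since $\hat h^{1/2}$ is a seminorm, $\hat h(T)\leq\max_i\hat h(Q_i)$. So $T$ has small Weierstrass coordinates, and $L$ is unramified outside a small integer by Lemma \ref{lem:primes}(a). We may also assume that $P\neq T$, since otherwise $\xi(P)$ is small.

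The divisor $D-mT$ is principal. We claim that it is the divisor of a small $g\in L(C)$, and that the valuations of $g(P)$ are divisible by $m$ outside a small integer.

If $T$ is at infinity, Lemma \ref{lem:RR} applied to $mT-D$ gives $g$. By $(*)$ for $g$ and $1/g$, the value $g(P)$ is a unit outside a small integer.

Suppose that $T$ is not at infinity. The translates $\xi_T(Q):=\xi(Q-T)$ and $\zeta_T(Q):=\zeta(Q-T)$ are small by the addition formula. The monomials $\xi_T^i\zeta_T^j$ with $j\leq1$ and $2i+3j\leq m$ form a basis of $H^0(mT)$. In this basis, vanishing at the $Q_i$ is a linear system with small coefficients. Its solution space is the line $H^0(mT-D)$, which is defined over $L$. So (H3) gives a small $g$.

Let $b:=\xi-\xi(T)$ if $[2]T\neq O$, and $b:=\zeta$ otherwise. This small function has a simple zero at $T$, and its only pole is $O$. The functions $1/g$ and $gb^m$ have poles only at infinity. They have no common zero, since the first vanishes only at $T$ and the second does not vanish there. By $(*)$ and Lemma \ref{lem:primes}(c), at each place $v$ outside a small integer one of their values at $P$ is a unit. Accordingly $v(g(P))=0$ or $v(g(P))=-m\,v(b(P))$. This proves the claim.

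It remains to bound the degree of the field $K$ of Lemma \ref{lem:descent}, with $\mu=m$. As $D$ is defined over $\Q$, the function $\sigma g/g$ has divisor $m(T-\sigma T)$ for every $\sigma\in\Gal(\Qbar/\Q)$. The functions whose divisor is divisible by $m$, taken modulo $m$-th powers, form a group isomorphic to $\operatorname{Pic}^0(C_{\Qbar})[m]$, of order $m^2$. Hence $[K:\Qbar(C)]\leq m^3$.

Since $\ord_{Q_1}g\equiv1\pmod m$, the extension $K/\Qbar(C)$ is ramified. So $K$ has genus at least $2$, and Lemma \ref{lem:descent} reduces us to Case 1.

\medskip\noindent\emph{Case 3: $\gamma=1$ and $m=1$.} Here $L_0=\Q$. Put $L:=\Q(e_1,e_2,e_3)$ and $g_i:=\xi-e_i$. By Lemma \ref{lem:primes}(a), $L$ is unramified outside a small integer. We may assume that no $g_i(P)$ is zero, since otherwise $\xi(P)$ is small.

Outside a small integer the $g_i(P)$ are integral and their differences are units, so at most one of them is a nonunit. Their product is $\zeta(P)^2$, so all three have even valuation there. The Galois group permutes the $g_i$, and their square roots generate an unramified extension $K/\Qbar(C)$ of degree $4$. Lemma \ref{lem:descent}, applied to $g_1,g_2$ with $\mu=2$, gives a curve of genus $1$ with four points at infinity. This is Case 2.

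\medskip\noindent\emph{Case 4: $\gamma=0$ and $m\geq3$.} Lemma \ref{lem:RR} gives a small $g\in L_0(C)$ with divisor $D-mQ_1$. By $(*)$, $g(P)$ is a unit outside a small integer. Each $\sigma g/g$ has divisor $m(Q_1-\sigma Q_1)$, so it is an $m$-th power in $\Qbar(C)$.

Thus, with $\mu=m$, we have $K=\Qbar(C)(g^{1/m})$. This extension has degree $m$, is totally ramified above each $Q_i$, and is unramified elsewhere. It has genus $(m-1)(m-2)/2\geq1$ and $m$ points at infinity. Lemma \ref{lem:descent} reduces us to Case 1 or Case 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:siegel}.]
Take $\Theta:=1+\eta+\log N$ and apply Lemma \ref{lem:monic}. A singular zero is small. A nonsingular zero $(a,b)\in\Z[1/N]^2$ gives a rational point $P$ on the small curve defined by $f^*$, with $x(P)=a-\lambda b\in\Z[1/N]$. By Proposition \ref{prop:siegel}, $x(P)$ is small. Then $y(P)=c_0b$ is small by Lemma \ref{lem:test}(b), and so are $a$ and $b$.
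\end{proof}

\section{Curves of genus zero with at most two points at infinity.}\label{sec:rational}

This section does not use Hypothesis \ref{hyp}.

\begin{proof}[Proof of Proposition \ref{prop:structure}.]
Take $d=\Theta=s$. Then small integers, and small polynomials over $\Z$, have bit length at most $(2s)^c$.

Let $(a,b)\in R^2$ be a zero of $f$. A family for a factor of $f$ is a family for $f$. So by (H2) we may replace $f$ by a small primitive factor that is irreducible over $\Q$ and vanishes at $(a,b)$. By Lemma \ref{lem:monic}, we are in case (i) unless $(a,b)$ is nonsingular and $f$ is absolutely irreducible. If $f$ is hyperbolic we are in case (iii).

So we may assume that the small curve $C$ defined by $f^*$ has genus $0$ and one or two points at infinity. Our zero gives $P\in C(\Q)$ with $x(P)\in\Z$. The original coordinates are the small functions
\[ \alpha:=x+\lambda y/c_0,\qquad\beta:=y/c_0. \]
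They have poles only at infinity and are not both constant. They satisfy $f(\alpha,\beta)=0$ and $(\alpha(P),\beta(P))=(a,b)$.

We will use Cauchy's bound: if $\sum_{j\leq e}c_jw^j$ is a real Laurent polynomial with $c_e\neq0$, then it has the sign of $c_e$ whenever $w>1+\max_j|c_j/c_e|$. When the $c_j$ are small and lie in a field of degree at most $2$, the logarithm of this threshold is $\preccurlyeq\Theta$.

\medskip\noindent\emph{One point at infinity.} This point $Q_1$ is rational. Lemma \ref{lem:RR} gives a small $t\in\Q(C)$ with a simple pole at $Q_1$ and no other pole. By Lemma \ref{lem:primes}(b), after multiplying $t$ by a small nonzero integer we may assume that $t(P)\in\N$.

The functions $\alpha$ and $\beta$ are polynomials $A_0(t)$ and $B_0(t)$ over $\Q$, and these are small by Lemma \ref{lem:test}(b). Let $M$ be a small positive common denominator for their coefficients. Write $t(P)=t_0+Mt_1$ with $0\leq t_0<M$ and $t_1\in\N$. The polynomials
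\[ A(t):=A_0(t_0+Mt),\qquad B(t):=B_0(t_0+Mt) \]
are small, and their coefficients in positive degree are integers. Since $(A(t_1),B(t_1))=(a,b)$, their constant terms are integers too.

So $(A,B)$ is a linear family with member $(a,b)$, and for $R=\Z$ we are in case (ii). Let $R=\N$. If $t_1$ exceeds the Cauchy thresholds of $A$ and $B$, then $a,b\geq0$ shows that this is an $\N$-family. Otherwise $t_1$ is small, and we are in case (i).

\medskip\noindent\emph{Two points at infinity.} The field $L:=\Q(Q_1)=\Q(Q_2)$ has degree at most $2$. Lemma \ref{lem:RR} gives a small $w\in L(C)$ with divisor $Q_2-Q_1$. The functions $\alpha$ and $\beta$ are Laurent polynomials in $w$ over $L$. By Lemma \ref{lem:test}(b) they have bounded degree and small coefficients, and we are in case (i) if $w(P)$ is small.

Suppose that $L=\Q$. By Lemma \ref{lem:primes}(b) there is a small positive integer $\rho$ such that $\rho w(P)$ and $\rho/w(P)$ are integers. Their product is $\rho^2$, so $w(P)$ is small.

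Otherwise $L=\Q(\sqrt\Delta)$ with $\Delta$ squarefree, and $\Delta$ is small by Lemma \ref{lem:primes}(e). Write $w=u+v\sqrt\Delta$ with $u,v\in\Q(C)$. The conjugate $\overline w=u-v\sqrt\Delta$ is small and has divisor $Q_1-Q_2$. So $u$ and $v$ are small, with poles only at infinity. After multiplying $w$ by a small positive integer we may assume that $u(P),v(P)\in\Z$. The function
\[ k:=w\overline w=u^2-\Delta v^2 \]
is a nonzero small constant, and evaluating at $P$ shows that it is an integer. If $\Delta<0$, this equation shows that $u(P)$ and $v(P)$ are small, hence so is $w(P)$.

Finally let $\Delta>0$. Changing the signs of $u$ and $v$ replaces $w$ by $\pm w$ or $\pm k/w$, which at most interchanges $Q_1$ and $Q_2$. So we may assume that $u(P),v(P)\in\N$.

In the Laurent polynomials for $\alpha$ and $\beta$, substitute $w=u+v\sqrt\Delta$ and $w^{-1}=(u-v\sqrt\Delta)/k$. Since $\alpha,\beta,u,v$ are defined over $\Q$, we may replace each coefficient by its rational part. This gives
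\[ \alpha=A(u,v)/M,\qquad\beta=B(u,v)/M, \]
with small $A,B\in\Z[u,v]$ and a small positive integer $M$. Let $u_0,v_0\in[0,M)$ be the residues of $u(P),v(P)$ modulo $M$. Then $(\Delta,k,M,u_0,v_0,A,B)$ is a Pell family with member $(a,b)$. Its $\widetilde A$ and $\widetilde B$ are the Laurent polynomials for $\alpha$ and $\beta$.

For $R=\Z$ we are in case (ii). Let $R=\N$. If $w(P)$ exceeds the Cauchy thresholds of $\widetilde A$ and $\widetilde B$, then $a,b\geq0$ shows that this is an $\N$-family. Otherwise the integers $u(P),v(P)\in[0,w(P)]$ are small, and we are in case (i).
\end{proof}

\renewcommand\refname{References.}
\end{document}
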